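\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}

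\begin{document}

\title[Hydrodynamics through shocks without monotonicity]{Hydrodynamics through shocks for totally asymmetric particle systems without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Euler-scale hydrodynamic limit, for all times, for totally asymmetric zero-range processes whose jump rate has a positive limit and whose flux is concave. The rate need not be monotone, no artificial viscosity is added, and the initial configurations only need to have a limiting profile. The height function converges to the Hopf--Lax solution of the Hamilton--Jacobi equation, so the density converges to the entropy solution of the conservation law. Every non-increasing rate is covered, including condensing processes at supercritical densities. The proof applies a microscopic entropy inequality on the level sets of the height function itself.
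\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the first-order equation for a growing interface $h=h(t,x)$,
\begin{equation}\label{eq:HJ}
\partial_t h=J(-\partial_x h),
\end{equation}
or equivalently the Burgers-type conservation law for its tilt $\rho=-\partial_x h$,
\begin{equation}\label{eq:CL}
\partial_t\rho+\partial_x J(\rho)=0 .
\end{equation}
This is the law of large numbers underneath the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ}, which arises by expanding $J$ to second order and adding viscosity and noise. Solutions of \eqref{eq:CL} form shocks in finite time, and weak solutions are then no longer unique. The relevant one is the entropy solution, which dissipates every convex entropy and corresponds to the viscosity solution of \eqref{eq:HJ}. For strictly convex or concave $J$, one strictly convex entropy is enough to identify it \cite{Panov,DOW}.

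The universality problem is to derive these equations from microscopic dynamics. For fluctuations around a constant density there are robust methods. The stochastic Burgers equation was obtained from weakly asymmetric systems in \cite{BG,GJS}, and from totally asymmetric zero-range processes with increasing, nearly linear rates by Hayashi \cite{Hayashi}. Away from equilibrium, even the leading order \eqref{eq:CL} is known only under restrictions. If the system is \emph{attractive}, that is, order preserving, coupling methods give the entropy solution for all times \cite{Rez,Sep,BGRS}; see \cite[Chapter 8]{KL}, and \cite{ABBS} for a recent example. A zero-range process is attractive exactly when its rate is non-decreasing. Without attractiveness, the relative entropy method \cite{Yau} applies only until the first shock. Fritz, T\'oth and Nagy \cite{Fritz,FT,FN} passed through shocks by compensated compactness, but they had to add a symmetric dynamics whose strength diverges with the size of the system. As far as we know, the problem has remained open for fixed dynamics that cannot be mapped to an attractive one. Decreasing rates bring a second difficulty, since the excess mass above a critical density condenses on few sites \cite{Evans,GSS}. The supercritical hydrodynamics was predicted by Sch\"utz and Harris \cite{SH}. The rigorous results that we know concern mean-zero jumps, and give either subcritical smooth solutions \cite{Sta} or generalized Young measure limits \cite{LS}.

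We resolve both problems for totally asymmetric zero-range processes with concave flux. We show that \eqref{eq:HJ} holds for all times, at all densities, and even when the initial profile contains point masses. Concavity is automatic when the rate is non-increasing.

The classical two-block estimate \cite{GPV} reaches only lengths $o(\sqrt n)$ in a system of size $n$, and the usual obstacle is to control oscillations at lengths between $\sqrt n$ and $n$. We never estimate them. Instead we apply the second law of thermodynamics on a random space-time domain, a level set of the height function at a mesoscopic resolution. A typical level set has perimeter $O(n)$, so conditioning on it costs only $o(n)$ in entropy. On the macroscopic side we follow De Lellis, Otto and Westdickenberg \cite{DOW}, who combined level sets with Tartar's inequality \cite{Tartar} to prove their single-entropy theorem. Localized entropy balances go back to Jensen and Varadhan \cite{Jensen,Var}, and the identification of microscopic with thermodynamic entropy to Kosygina \cite{Kos}. Our local equilibrium estimates rest on a non-equilibrium form of the integration by parts used in \cite{Hayashi}. We do not treat non-concave fluxes, and we prove nothing about fluctuations around the limit.

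\section{Main results}

\subsection{Hopf--Lax solution}
Let $J:[0,\infty)\to[0,1]$ be concave, non-decreasing and Lipschitz, with $J(0)=0$ and $\sup J=1$. For $v\ge0$ put
\[
J^*(v)=\sup_{u\ge0}\{J(u)-vu\}.
\]
This function is convex and continuous, equals $1$ at $v=0$, and vanishes for $v\ge J'(0)$. Moreover $J(u)=\inf_{v\ge0}\{J^*(v)+vu\}$.

\begin{definition}
A \emph{profile of mass $M\ge0$} is a non-increasing right-continuous function $h_0$ on $\R$ with $h_0(x+1)=h_0(x)-M$. The \emph{Hopf--Lax solution} started from $h_0$ is
\begin{equation}\label{eq:HL}
h(t,x)=\inf_{v\ge0}\{h_0(x-vt)+tJ^*(v)\}.
\end{equation}
\end{definition}

The infimum may be restricted to $v\le J'(0)$, so $h$ is continuous or Lipschitz when $h_0$ is. In the Lipschitz case it is classical that $h$ is the viscosity solution of \eqref{eq:HJ}, that it satisfies \eqref{eq:HJ} almost everywhere, and that $\rho=-\partial_xh$ is the entropy solution of \eqref{eq:CL}; see \cite{KR}. A jump of $h_0$ represents a point mass.

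\subsection{Model and result}
Write $\Z_+=\{0,1,\dots\}$ and $\T_n=\Z/n\Z$. Let $\delta_j$ be the configuration with one particle at $j$. The totally asymmetric zero-range process on $\Z_+^{\T_n}$ has generator
\[
Lf(\eta)=\sum_{j\in\T_n}g(\eta_j)\{f(\eta-\delta_j+\delta_{j+1})-f(\eta)\}.
\]

\begin{assumption}\label{ass:rate}
We have $g(0)=0$, $g(k)>0$ for $k\ge1$, and $\lim_{k\to\infty}g(k)=1$.
\end{assumption}

Any other positive limit reduces to this one by a change of time unit. Put $w(0)=1$, $w(k)=1/(g(1)\cdots g(k))$, and
\[
Z(\alpha)=\sum_{k\ge0}w(k)\alpha^k,\qquad \nu_\alpha(k)=\frac{w(k)\alpha^k}{Z(\alpha)},\qquad R(\alpha)=\sum_{k\ge0}k\,\nu_\alpha(k).
\]
The radius of convergence of $Z$ is $1$, and $R$ is strictly increasing on $[0,1)$. The \emph{critical density} is $\rho_c=R(1-)\in(0,\infty]$. If it is finite, then $Z(1)<\infty$ and $R(1)=\rho_c$. The \emph{flux} is
\[
J(u)=R^{-1}(u)\quad(u<\rho_c),\qquad J(u)=1\quad(u\ge\rho_c).
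\]

\begin{assumption}\label{ass:concave}
The flux $J$ is concave.
\end{assumption}

Since $J'(0)=g(1)$, the flux has the properties listed in the previous subsection.

For each $n$ we start from a deterministic configuration with $M_n$ particles, and write $\PP$ and $\EE$ for the law of the process and its expectation. Extend $\eta$ periodically to $\Z$. The height function $H_j(t)$, $j\in\Z$, satisfies $H_{j-1}-H_j=\eta_j$, and $H_j$ increases by one at each jump from $j$ to $j+1$ modulo $n$. Its Euler scaling is
\[
h^n(t,x)=n^{-1}H_{\lfloor nx\rfloor}(nt).
\]
This function is non-decreasing in $t$ and non-increasing in $x$.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:rate} and \ref{ass:concave} hold. Suppose that $h^n(0,x)\to h_0(x)$ at every continuity point of a profile $h_0$, and let $h$ be given by \eqref{eq:HL}. Then, for every $t>0$ and every continuity point $x$ of $h(t,\cdot)$,
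\[
h^n(t,x)\longrightarrow h(t,x)\quad\text{in probability.}
\]
In particular, the empirical measure with mass $\eta_j(nt)/n$ at $j/n$ converges weakly to $-\partial_xh(t,\cdot)$ in probability. If $h_0$ is continuous, the convergence of $h^n$ is uniform on compact sets.
\end{theorem}

Random initial data whose profiles converge in probability are covered by conditioning. We also obtain local equilibrium.

\begin{corollary}\label{cor:LE}
Suppose in addition that $h_0$ is Lipschitz. Fix $T>0$ and choose $(t,j)$ uniformly in $[0,nT]\times\T_n$. Then $((t,j)/n,\eta_j(t))$ converges in law to $(Y,k)$, where $Y$ is uniform and, given $Y$, $k$ has law $\nu_{J(\rho(Y))}$.
\end{corollary}

\subsection{Relation to condensation}
The concavity assumption holds for the whole class of rates opposite to the attractive one.

\begin{proposition}
If $g$ satisfies Assumption \ref{ass:rate} and is non-increasing on $\{1,2,\dots\}$, then $J$ is concave.
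\end{proposition}
\begin{proof}
The sequence $w$ is log-convex and $w(0)=1$. Kaluza's theorem \cite{Kaluza} states that then $1/Z(\alpha)=1-\sum_{k\ge1}b_k\alpha^k$ with all $b_k\ge0$. Hence $\log Z$ and $R=\alpha(\log Z)'$ have non-negative Taylor coefficients. So $R$ is convex and $J$ is concave.
\end{proof}

The standard example is $g(k)=1+b/k$ with $b>2$, for which $\rho_c=1/(b-2)$ \cite{Evans,GSS}. Where $\rho>\rho_c$, Corollary \ref{cor:LE} says that a typical site has the critical law $\nu_1$. The excess density $\rho-\rho_c$ is thus carried by a vanishing fraction of the sites. If all particles start at the origin, then \eqref{eq:HL} gives $h(t,x)-h_0(x)=tJ^*(x/t)$ for $0<x<1$ and small $t$: the condensate melts at unit rate into a rarefaction fan.

\section{Proof outline}

Fix $T$ and observe the process on $[0,nT]$. We have $M_n/n\to M$. Write $\bar g=\sup g$. Constants $C$ and $c$ do not depend on $n$, nor on the parameters $\eps$ and $A$ below, unless a subscript indicates it.

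The upper bound in Theorem \ref{thm:main} follows from local equilibrium and concavity. The lower bound must exclude non-entropic shocks, and it follows from the next theorem. Let $\cO_\lambda(z)$ be the closed square with centre $z$ and side $2\lambda$.

\begin{theorem}[No dips]\label{thm:dip}
Let $z\in(0,T)\times\R$, and let $\zeta$ be $C^1$ near $z$, with
\[
\partial_x\zeta(z)<0,\qquad \partial_t\zeta(z)<J(-\partial_x\zeta(z)).
\]
Then, for every sufficiently small $\lambda$ and every $\kappa>0$, the probability of the event
\begin{equation}\label{eq:dip}
\inf_{\cO_{\lambda/2}(z)}(h^n-\zeta)+\kappa\le\inf_{\cO_\lambda(z)\setminus\cO_{\lambda/2}(z)}(h^n-\zeta)
\end{equation}
tends to zero.
\end{theorem}

The proof uses the thermodynamic entropy and its flux,
\[
s(u)=u\log J(u)-\log Z(J(u)),\qquad q(u)=J(u)\log J(u)-J(u),
\]
with $s(0)=q(0)=0$. They satisfy $s'=\log J$ and $q'=s'J'$. Thus $s$ is convex, $s(u)=o(u)$ at infinity, and $q$ is bounded. On the event \eqref{eq:dip}, the function $h^n-\zeta$ has closed level curves. Concavity of $J$ forces the outflow of $(s,q)$ through them to be positive, of order $n$ (Section \ref{sec:level}). The entropy inequality of Section \ref{sec:entropy} shows that it is at most $o(n)$.

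We use three mesoscopic scales,
\[
\ell=\lfloor n^{1/30}\rfloor,\qquad K=\lfloor n^{1/10}\rfloor,\qquad \tau=AK,
\]
where $A$ is a large integer that does not depend on $n$. The local jump rate and the local density are
\[
W_j=\frac1\ell\sum_{i=1}^{\ell}g(\eta_{j-i}),\qquad \eta^L_j=\frac1L\sum_{i=0}^{L-1}\eta_{j-i}.
\]
Given an origin $(t^0,j^0)$, a \emph{cell} is an index $b=(b_1,b_2)\in\Z^2$, attached to the grid point
\[
(t_b,j_b)=(t^0+b_1\tau,\;j^0+b_2K).
\]
We consider only cells with $(t_b,j_b)/n$ in a fixed closed square in $(0,T)\times\R$ of side less than $1/2$. For a function of cells, $\nabla_t$ and $\nabla_x$ denote the backward differences in $b_1$ and $b_2$. With $H(b)=H_{j_b}(t_b)$, the density and the current of a cell are
\[
u_b=-K^{-1}\nabla_xH(b)=\eta^K_{j_b}(t_b),\qquad I_b=\tau^{-1}\nabla_tH(b).
\]
Finally, $\langle\cdot\rangle_b$ is the average over the window
\[
[t_b,t_b+2\tau)\times\{j_b+K,\dots,j_b+3K-1\}.
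\]
This window lies to the right of the particles counted in $u_b$.

Call a cell \emph{heavy} if $u_b>3A$, and \emph{light} otherwise. Heavy cells are rare, but they can carry a positive fraction of the mass. They are controlled by the following lemma, proved in Section \ref{sec:heavy}.

\begin{lemma}\label{lem:heavy}
Let $\delta>0$ and let $A$ be large enough. For any choice of origin, the following holds with probability tending to one: $I_b\le2\bar g$ for all cells, and $\langle W\rangle_b\ge1-\delta$ for all heavy cells.
\end{lemma}

\section{Local equilibrium}

\subsection{Preliminaries}
For a probability $p$ on $\Z_+$ with finite mean $m(p)$, put
\[
\cS(p)=\sum_kp(k)\log\frac{p(k)}{w(k)},\qquad d(p,\alpha)=\sum_{k\ge0}|g(k+1)p(k+1)-\alpha p(k)|.
\]
Note that $d(p,\alpha)=0$ only if $p=\nu_\alpha$, and that $\cS(\nu_{J(a)})=s(a)$ for all $a\ge0$.

\begin{lemma}\label{lem:onesite}
For every $\eps>0$ there is $C_\eps$ such that, for all $p$ and all $a\ge0$,
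\[
|\cS(p)-s(a)|\le\eps(1+a+m(p))+C_\eps\,d(p,J(a)).
\]
Moreover $|\cS(p)|\le C(1+m(p))$.
\end{lemma}
\begin{proof}
We have $\log w(k)=o(k)$, and $0\le-y\log y\le y\sqrt k+e^{-\sqrt k}$ for $y\in[0,1]$. So the $k$-th term of $\cS(p)$ is at most $p(k)\,o(k)+e^{-\sqrt k}$ in absolute value. This gives the second claim. It also shows that $|\cS(p)|\le\eps m(p)/2+C_\eps$, and that $\cS$ is continuous for pointwise convergence on each set $\{m\le B\}$.

Since $s(a)=o(a)$, the first claim holds when $a+m(p)\ge B$, for a suitable $B=B(\eps)$. The set $\{a+m(p)\le B\}$ is compact. On it, the left side is continuous, while $d(p,J(a))$ is lower semicontinuous and vanishes only where the left side does. Hence $d$ is bounded below on the part where the left side is at least $\eps$.
\end{proof}

Let $\QQ$ be a probability on paths whose density with respect to $\PP$ is bounded above and bounded away from zero. Write $\Ent(\QQ)$ for its relative entropy with respect to $\PP$, and $E$ for its expectation. By Girsanov's theorem for jump processes (see \cite{Leo}), jumps from $j$ have a predictable intensity $\tilde g_j(t)$ under $\QQ$, and
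\begin{equation}\label{eq:cost}
\Ent(\QQ)=\int_0^{nT}\sum_j\cC_j\,dt,\qquad \cC_j=E\Big[\tilde g_j\log\frac{\tilde g_j}{g(\eta_j)}-\tilde g_j+g(\eta_j)\Big].
\end{equation}
The integrand in $\cC_j$ is at least $(\sqrt{\tilde g_j}-\sqrt{g(\eta_j)})^2$. Hence, for every $\eps>0$,
\begin{equation}\label{eq:gtilde}
E|\tilde g_j-g(\eta_j)|\le\eps+C_\eps\cC_j .
\end{equation}

The law $\mu=\mu_t$ of $\eta(t)$ under $\QQ$ is absolutely continuous in $t$. By irreducibility it charges every configuration with $M_n$ particles when $t>0$. For $\Lambda\subset\T_n$ let $\mu_\Lambda$ be its marginal, and put
\[
f_\Lambda(\xi)=\frac{\mu_\Lambda(\xi)}{w(\xi)},\qquad w(\xi)=\prod_{j\in\Lambda}w(\xi_j),\qquad \cH_\Lambda=E\log f_\Lambda(\eta_\Lambda).
\]
Let $r_j$ be the ratio of the values of $f_\Lambda$ after and before a jump across the bond $(j,j+1)$. For almost every $t$,
\begin{equation}\label{eq:dH}
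\frac{d}{dt}\cH_\Lambda=\sum_jE[\tilde g_j\log r_j].
\end{equation}
We estimate such terms by Young's inequality. For a non-negative function $r$ and a bounded function $\theta$ of the configuration,
\begin{equation}\label{eq:young}
E[\tilde g_j\log r]\le\cC_j+E[g(\eta_j)(re^{-\theta}-1)]+E[\tilde g_j\theta].
\end{equation}
We also use the chain rule. If $j\notin V$ and $p_{j|V}$ is the conditional law of $\eta_j$ given $\eta_V$, then
\begin{equation}\label{eq:chain}
\cH_{V\cup\{j\}}-\cH_V=E\,\cS(p_{j|V}).
\end{equation}

Define the measures $\mu^j(\xi)=\mu(\xi+\delta_j)g(\xi_j+1)$, and put
\[
\cD_j=\sum_\xi\Big(\sqrt{\mu^j(\xi)}-\sqrt{\mu^{j+1}(\xi)}\Big)^2 .
\]

\begin{lemma}[Entropy production]\label{lem:prod}
We have $\int_0^{nT}\sum_j\cD_j\,dt\le2\Ent(\QQ)+Cn$.
\end{lemma}
\begin{proof}
Take $\Lambda=\T_n$, and apply \eqref{eq:young} with $r=\sqrt{r_j}$ and $\theta=0$. Since $w(\xi+\delta_j)g(\xi_j+1)=w(\xi)$, we have $E[g(\eta_j)\sqrt{r_j}]=\sum_\xi\sqrt{\mu^j(\xi)\mu^{j+1}(\xi)}$. The total mass of $\mu^j$ is $Eg(\eta_j)$. Summing over $j$ gives
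\[
\frac{d}{dt}\cH_{\T_n}\le2\sum_j\cC_j-\sum_j\cD_j .
\]
Finally $|\cH_{\T_n}|\le Cn$, by \eqref{eq:chain} and Lemma \ref{lem:onesite}.
\end{proof}

\begin{lemma}[Integration by parts]\label{lem:ibp}
For bounded $F$ and $i<j$,
\[
\big|E[g(\eta_j)F(\eta-\delta_j)]-E[g(\eta_i)F(\eta-\delta_i)]\big|\le2\sqrt{\bar g}\,\|F\|_\infty\sum_{l=i}^{j-1}\sqrt{\cD_l}.
\]
\end{lemma}
\begin{proof}
The left side is $|\mu^j(F)-\mu^i(F)|$. By the Cauchy--Schwarz inequality, $\sum_\xi|\mu^l(\xi)-\mu^{l+1}(\xi)|\le2\sqrt{\bar g\cD_l}$.
\end{proof}

Put
\[
\Delta_j=2\sqrt{\bar g}\sum_{i=1}^\ell\sqrt{\cD_{j-i}},\qquad \cE_j(a)=E|W_j-J(a)|+\Delta_j .
\]

\begin{lemma}\label{lem:cond}
\textup{(a)} If $V$ is disjoint from $\{j-\ell,\dots,j\}$, then for every $a\ge0$,
\[
E\big|E[g(\eta_j)\,|\,\eta_V]-J(a)\big|\le E\,d(p_{j|V},J(a))\le\cE_j(a).
\]
\textup{(b)} For every $\eps>0$ we have $E(W_j-1)_+\le2\eps+C_\eps(\ell^{-1}+\Delta_j)$.
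\end{lemma}
\begin{proof}
(a) Write $p=p_{j|V}$. The first inequality is the triangle inequality. For the second, let $F$ be a function of $(\eta_V,\eta_j)$ with $|F|\le1$. It does not depend on the sites $i\in\{j-\ell,\dots,j-1\}$. Averaging Lemma \ref{lem:ibp} over these $i$ gives
\[
\big|E[g(\eta_j)F(\eta-\delta_j)]-J(a)EF\big|\le\cE_j(a).
\]
Now let $F$ be, on $\{\eta_j=k\}$, the sign of $g(k+1)p(k+1)-J(a)p(k)$.

(b) Put $\psi(k)=\prod_{l=1}^k\max\{1,g(l)/(1+\eps)\}$. Then $1\le\psi\le C_\eps$ and $g(k)\psi(k-1)\le(1+\eps)\psi(k)$ for $k\ge1$. Take $F=\psi(\eta_j)G$ with $G=(W_j-1-\eps)_+$. Removing a particle changes $G$ by at most $\bar g/\ell$. So Lemma \ref{lem:ibp}, averaged over $i$ as before, gives
\[
E[W_j\psi(\eta_j)G]\le(1+\eps)E[\psi(\eta_j)G]+C_\eps(\ell^{-1}+\Delta_j).
\]
Thus $EG^2\le C_\eps(\ell^{-1}+\Delta_j)$. Conclude with $(W_j-1)_+\le2\eps+G^2/\eps$.
\end{proof}

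\subsection{The replacement principle}
In this subsection $\QQ=\PP$. Put $K'=\lfloor n^{1/5}\rfloor$.

\begin{theorem}\label{thm:repl}
Choose $(t,j)$ uniformly in $[0,nT]\times\T_n$. For $L\in\{K,K'\}$, and uniformly in $0\le l\le3K$,
\[
\EE\big|W_{j+l}(t)-J(\eta^L_j(t))\big|\longrightarrow0 .
\]
\end{theorem}
\begin{proof}
Let $l$ depend on $n$, and choose $i$ uniformly in $\{j-L+1,\dots,j\}$. Both $\eta^L_j$ and $\eta_i$ have mean $M_n/n$. So, along a subsequence,
\begin{equation}\label{eq:limitvec}
\big((t,j)/n,\;W_{j+l},\;\eta^L_j,\;\eta_i\big)\Longrightarrow(Y,\alpha,u,k).
\end{equation}
It suffices to show that $\alpha=J(u)$ almost surely.

Let $G$ be a compactly supported Lipschitz function of the first three variables. Let $\psi$ be either the indicator of a point or the identity on $\Z_+$. Then $F=\psi(\eta_i)G$ satisfies $\|F\|_\infty\le CL$. Apply Lemma \ref{lem:ibp} between $i$ and each site in the average $W_{j+l}$. These sites are within distance $CK'$ of $i$. By Lemma \ref{lem:prod}, the space-time average of $\sqrt{\cD}$ is at most $Cn^{-1/2}$. So the averaged error is at most $CLK'n^{-1/2}\to0$.

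Removing a particle changes $G$ by at most $C/\ell$, and the site $i$ has weight at most $1/\ell$ in $W_{j+l}$. These two effects contribute at most $C\,\EE(1+\eta_i)/\ell\to0$. Therefore
\begin{equation}\label{eq:stein}
\EE\big[\{g(\eta_i)\psi(\eta_i-1)-W_{j+l}\psi(\eta_i)\}G\big]\longrightarrow0 .
\end{equation}

Taking indicators for $\psi$ shows that, given $(Y,\alpha,u)$, the variable $k$ has law $\nu_\alpha$. In particular $\alpha\le1$. The average of $\eta_i$ over $i$ is $\eta^L_j$, so Fatou's lemma gives $R(\alpha)\le u$.

Now take $\psi(k)=k$, and write
\[
g(k)(k-1)-\alpha k=(1-\alpha)k+\gamma(k),\qquad \gamma(k)=g(k)(k-1)-k .
\]
In the first term we may replace $\eta_i$ by its average $\eta^L_j$. The second term is uniformly integrable, because $\gamma(k)=o(k)$, and its mean under $\nu_\alpha$ is $(\alpha-1)R(\alpha)$. Hence \eqref{eq:stein} gives
\[
(1-\alpha)(u-R(\alpha))=0\quad\text{almost surely.}
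\]
So either $u=R(\alpha)$, or $\alpha=1$ and $u\ge\rho_c$. In both cases $\alpha=J(u)$.
\end{proof}

\begin{corollary}\label{cor:cells}
For every $A$, the origin can be chosen, depending on $n$, so that
\[
\frac{K\tau}{n^2}\sum_b\EE\Big[\big\langle|W-J(u_b)|\big\rangle_b+|I_b-J(u_b)|\Big]\longrightarrow0 .
\]
\end{corollary}
\begin{proof}
It suffices to prove the convergence for a uniformly random origin. For $|\sigma|\le2\tau$, conservation of mass gives
\[
\EE|\eta^{K'}_j(t+\sigma)-\eta^{K'}_j(t)|\le4\bar g\tau/K'\to0.
\]
By Theorem \ref{thm:repl}, consecutive terms of the list
\[
W_{j+l}(t+\sigma),\quad J(\eta_j^{K'}(t+\sigma)),\quad J(\eta_j^{K'}(t)),\quad W_j(t),\quad J(\eta^K_j(t))
\]
are therefore close in mean, after averaging over $(t,j)$. This holds uniformly in $0\le l\le3K$ and $|\sigma|\le2\tau$, and it handles the first term.

For the second, $H_j$ differs from $\ell^{-1}\sum_{i=1}^\ell H_{j-i}$ by at most $\ell\eta^\ell_j$, whose average is $O(\ell)=o(\tau)$. The increment of $\ell^{-1}\sum_iH_{j-i}$ over a time $\tau$ is $\int W_j\,dt$ plus a martingale of variance $O(\tau)$. So $I_b$ is close in mean to the average of $W_{j_b}$ over $[t_b-\tau,t_b]$, and hence to $J(u_b)$.
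\end{proof}

\section{The entropy inequality}\label{sec:entropy}

Let $\Omega$ be a finite set of cells, and let $a_b\ge0$ be numbers attached to the cells. The outflow of entropy from $\Omega$ is
\begin{equation}\label{eq:X}
X(\Omega,a)=-\sum_b\big\{K\,s(a_b)\,\nabla_t\one_\Omega(b)+\tau\,q(a_b)\,\nabla_x\one_\Omega(b)\big\}.
\end{equation}
Write $\omega^t_b=K|\nabla_t\one_\Omega(b)|$ and $\omega^x_b=\tau|\nabla_x\one_\Omega(b)|$ for the lengths of the boundary edges. Define the random variable
\[
e_b(a)=\Big(\big\langle|W-J(a)|-2(W-1)_+\big\rangle_b\Big)_+ .
\]
Since $J\le1$, it satisfies the two bounds
\begin{equation}\label{eq:eb}
e_b(a)\le\big\langle|W-J(a)|\big\rangle_b,\qquad e_b(a)\le\big(2-J(a)-\langle W\rangle_b\big)_+ .
\end{equation}

\begin{theorem}\label{thm:entropy}
For every $\eps>0$ there is $C_\eps$ with the following property. Fix $A$ and let $n$ be large. Then, for every deterministic pair $(\Omega,a)$ and every $\QQ$ with bounded density with respect to $\PP$,
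\[
X(\Omega,a)\le E\sum_b\Big\{\eps\,\omega^t_b\big(a_b+\langle\eta\rangle_b\big)+(\omega^t_b+\omega^x_b)\big(\eps+C_\eps e_b(a_b)\big)\Big\}+C_\eps\Ent(\QQ)+\eps n .
\]
\end{theorem}

\begin{proof}
We may assume that the density is bounded away from zero. Indeed, we can replace $\QQ$ by $(1-\vartheta)\QQ+\vartheta\PP$, which does not increase the entropy, and then let $\vartheta\to0$. It suffices to prove the inequality with $C\eps$ in place of $\eps$.

\emph{Step 1: a fixed set of sites.} Let $\Lambda\subset\T_n$ be such that all components of $\Lambda$ and of its complement have at least $K$ sites. Call the bond $(j,j+1)$ an \emph{entry} if only $j+1$ lies in $\Lambda$, and an \emph{exit} if only $j$ does. The identity $w(\xi+\delta_j)g(\xi_j+1)=w(\xi)$ and a change of variables give
\begin{align*}
E[g(\eta_j)r_j]&\le Eg(\eta_{j+1})&&\text{if }j,j+1\in\Lambda,\\
E[g(\eta_j)r_j]&\le1&&\text{at an exit},\\
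E[r_j]&\le Eg(\eta_{j+1})&&\text{at an entry}.
\end{align*}
At an entry, $r_j=f_\Lambda(\eta_\Lambda+\delta_{j+1})/f_\Lambda(\eta_\Lambda)$ is a function of $\eta_\Lambda$.

For an interior bond, \eqref{eq:young} with $\theta=0$ gives
\[
E[\tilde g_j\log r_j]\le\cC_j+Eg(\eta_{j+1})-Eg(\eta_j).
\]

At an entry, put $\hat g=E[g(\eta_j)\,|\,\eta_\Lambda]$ and $\theta=\log(\hat g+\eps)$. Then $E[g(\eta_j)r_je^{-\theta}]\le E[r_j]$, so
\[
E[\tilde g_j\log r_j]\le\cC_j+Eg(\eta_{j+1})+E[\hat g\log(\hat g+\eps)-\hat g]+C_\eps E|\tilde g_j-g(\eta_j)|.
\]
We have $\hat g\log(\hat g+\eps)\le\hat g\log\hat g+\eps$, and the function $y\log y-y$ is uniformly continuous on $[0,\bar g]$. Use Lemma \ref{lem:cond}(a) with $V=\Lambda$, and \eqref{eq:gtilde} with a smaller $\eps$. For any $a\ge0$ we obtain
\[
E[\tilde g_j\log r_j]\le Eg(\eta_{j+1})+q(a)+3\eps+C_\eps(\cC_j+\cE_j(a)).
\]

At an exit, take $\theta=-\log(J(a)+\eps)$. Then
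\[
E[\tilde g_j\log r_j]\le\cC_j+J(a)+\eps-Eg(\eta_j)-E[\tilde g_j]\log(J(a)+\eps).
\]
By \eqref{eq:gtilde} and Lemma \ref{lem:cond}(a) with $V=\emptyset$, we may replace $E[\tilde g_j]$ by $J(a)$. This gives
\[
E[\tilde g_j\log r_j]\le-Eg(\eta_j)-q(a)+3\eps+C_\eps(\cC_j+\cE_j(a)).
\]

The terms $Eg(\eta_j)$ cancel on each component of $\Lambda$. By \eqref{eq:dH}, for any choice of a number $a$ at each entry and each exit,
\begin{equation}\label{eq:vertical}
\frac d{dt}\cH_\Lambda\le\sum_{\text{entries}}q(a)-\sum_{\text{exits}}q(a)+\sum_{\text{entries, exits}}\{3\eps+C_\eps\cE_j(a)\}+C_\eps\sum_j\cC_j .
\end{equation}

\emph{Step 2: adding a block.} Let $U$ be an interval of $K$ sites disjoint from a set $\Lambda$. Add its sites to $\Lambda$ one at a time, from right to left. Lemma \ref{lem:cond}(a) applies at all but the last $\ell$ sites. At those we use $d(p,J(a))\le\bar g+1$. By \eqref{eq:chain} and Lemma \ref{lem:onesite},
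\begin{equation}\label{eq:horizontal}
|\cH_{\Lambda\cup U}-\cH_\Lambda-Ks(a)|\le\sum_{j\in U}\{\eps(1+a+E\eta_j)+C_\eps\cE_j(a)\}+C_\eps\ell .
\end{equation}

\emph{Step 3: following the domain in time.} Fix offsets $\sigma\in[0,\tau)$ and $i\in\{0,\dots,K-1\}$. Represent the cell $b$ by the rectangle
\[
[t_b+\sigma,\,t_b+\sigma+\tau)\times\{j_b+K+i+1,\dots,j_b+2K+i\}.
\]
Let $\Lambda(t)$ be the section at time $t$ of the union of the rectangles of $\Omega$. It is empty at early and at late times, so the total change of $\cH_{\Lambda(t)}$ is zero.

While $\Lambda(t)$ is constant, apply \eqref{eq:vertical}, using the number $a_b$ on the left side of the rectangle $b$. When $\Lambda(t)$ changes, add and remove blocks one at a time and apply \eqref{eq:horizontal}, using $a_b$ on the bottom side of the rectangle $b$. The main terms sum to $-X(\Omega,a)$.

Now average over the offsets. The left and bottom sides of $b$ then sweep out parts of the window of $b$, with bounded densities. Using \eqref{eq:cost} and $\ell/K\to0$, we obtain
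\[
X(\Omega,a)\le\sum_b\Big\{C\eps\,\omega^t_b(a_b+E\langle\eta\rangle_b)+(\omega^t_b+\omega^x_b)\big(C\eps+C'_\eps\langle\cE(a_b)\rangle_b\big)\Big\}+C'_\eps\Ent(\QQ),
\]
where $C'_\eps$ does not depend on $A$.

It remains to replace $\cE$ by $e_b$. By the definition of $e_b$ and Lemma \ref{lem:cond}(b), applied with $\eps/C'_\eps$,
\[
C'_\eps\langle\cE(a_b)\rangle_b\le C'_\eps E\,e_b(a_b)+4\eps+C_\eps(\ell^{-1}+\langle\Delta\rangle_b).
\]
By the inequality of arithmetic and geometric means, $C_\eps\Delta_j\le\eps+C''_\eps\ell\sum_{i=1}^\ell\cD_{j-i}$. We have $\omega^t_b+\omega^x_b\le2\tau$, and each space-time point lies in at most four windows. So the total contribution of the $\cD$ terms is at most
\[
CC''_\eps\,\frac{\ell^2}{K}\int_0^{nT}\sum_j\cD_j\,dt .
\]
Since $\ell^2/K\to0$, Lemma \ref{lem:prod} bounds this by $\Ent(\QQ)+\eps n$ for large $n$.
\end{proof}

\section{Level sets of the height function}\label{sec:level}

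We now prove Theorem \ref{thm:dip}. Concavity enters through the following lemma.

\begin{lemma}\label{lem:sign}
Let $\rho_0>0$ and $J_0<J(\rho_0)$. There are $s_0,q_0\in\R$ and $c>0$ such that, for all $u\ge0$,
\begin{equation}\label{eq:sign}
(s(u)-s_0)(J(u)-J_0)-(q(u)-q_0)(u-\rho_0)\ge c(1+u).
\end{equation}
\end{lemma}
\begin{proof}
The function $s'$ is non-decreasing, $J'$ is non-increasing, and $q'=s'J'$. Chebyshev's integral inequality therefore gives Tartar's inequality
\[
\Gamma(u):=(s(u)-s(\rho_0))(J(u)-J(\rho_0))-(q(u)-q(\rho_0))(u-\rho_0)\ge0.
\]
Put $\beta=J(\rho_0)-J_0>0$ and $\hat s(u)=s(u)-s(\rho_0)-s'(\rho_0)(u-\rho_0)\ge0$. With
\[
s_0=s(\rho_0)-c_1,\qquad q_0=q(\rho_0)-\beta s'(\rho_0)+c_2,
\]
the left side of \eqref{eq:sign} equals
\[
\Gamma(u)+\beta\hat s(u)+c_1(J(u)-J_0)+c_2(u-\rho_0).
\]
Choose $0<u_1<\min\{\rho_0,\rho_c\}$ with $J(u_1)>J_0$. On $[u_1,\infty)$ we have $J-J_0\ge J(u_1)-J_0>0$. On $[0,u_1]$ we have $\hat s\ge\hat s(u_1)>0$. So, for small $c_1>0$, the sum of the first three terms is at least some $c_3>0$ everywhere. Take $c_2=c_3/(2\rho_0)$.
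\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dip}]
\emph{Step 1: parameters.} Apply Lemma \ref{lem:sign} with $\rho_0=-\partial_x\zeta(z)$ and $J_0=\partial_t\zeta(z)$. We have $|s(u)-s_0|+|q(u)-q_0|\le C(1+u)$. Hence, if $\lambda$ is small, then for all $z',z''\in\cO:=\cO_\lambda(z)$ and $u\ge0$,
\begin{equation}\label{eq:sign2}
(s(u)-s_0)\big(J(u)-\partial_t\zeta(z')\big)-(q(u)-q_0)\big(u+\partial_x\zeta(z'')\big)\ge c/2 .
\end{equation}
Since $s(u)=o(u)$, \eqref{eq:sign} also shows that $q(u)\le q_0$ for large $u$.

Fix $\eps>0$, take $C_\eps$ from Theorem \ref{thm:entropy}, and put $\delta=\eps/C_\eps$. Choose $A\ge1/\eps$ so large that Lemma \ref{lem:heavy} holds, that $1-J(3A)\le\delta$, and that every $u>3A$ satisfies
\begin{equation}\label{eq:large}
u\ge\sup_{\cO}|\partial_x\zeta|,\qquad q(u)\le q_0,\qquad |s(u)-s_0|\le\eps u .
\end{equation}
Choose the origin as in Corollary \ref{cor:cells}. Let $\mathcal A$ be the intersection of the event \eqref{eq:dip} with the event of Lemma \ref{lem:heavy}. It suffices to show that $\limsup_n\PP(\mathcal A)\le C\eps$.

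Sums below are over the cells whose grid point, together with its two predecessors, lies in $n\cO$. By conservation of mass,
\begin{equation}\label{eq:mass}
K\tau\sum_b(1+u_b+\langle\eta\rangle_b)\le Cn^2 .
\end{equation}

\emph{Step 2: a random level set.} For grid points in $n\cO$ define
\[
f(b)=H(b)-n\zeta\big((t_b,j_b)/n\big)-n\inf_{\cO}(h^n-\zeta)\ \ge0 .
\]
For some points $z',z''\in\cO$,
\begin{equation}\label{eq:grad}
\nabla_tf(b)=\tau\big(I_b-\partial_t\zeta(z')\big),\qquad \nabla_xf(b)=-K\big(u_b+\partial_x\zeta(z'')\big).
\end{equation}
Let $\chi(r)=\int_0^r(1-r'/(\kappa n))_+\,dr'$, so that $\chi(\infty)=\kappa n/2$. Choose a level $r$ with density $\chi'/\chi(\infty)$, independently of the process, and include it in $\PP$. Put
\[
\Omega=\{b:f(b)<r\}\ \text{ on }\mathcal A,\qquad \Omega=\emptyset\ \text{ otherwise.}
\]
By \eqref{eq:dip}, the grid points of $\Omega$ lie in $n\cO_{\lambda/2}(z)$. Let $\bar\EE$ denote the average over $r$ alone. On $\mathcal A$,
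\begin{equation}\label{eq:coarea}
\bar\EE\,\one_\Omega(b)=1-\frac{2}{\kappa n}\chi(f(b)).
\end{equation}
The level sets are nested. Hence \eqref{eq:grad} and the bound $I_b\le2\bar g$ give
\begin{equation}\label{eq:weights}
\bar\EE\,\omega^t_b\le C\,\frac{K\tau}{n},\qquad \bar\EE\,\omega^x_b\le C\,\frac{K\tau}{n}(1+u_b).
\end{equation}
Write $X=X(\Omega,u)$, where the numbers attached to the cells are their densities $u_b$.

\emph{Step 3: the upper bound.} Let $\Xi$ be the list of the boundary edges of $\Omega$, together with the integers $Ku_b$ for the cells $b$ to which these edges belong. It determines $\Omega$ and $X$. If there are $N$ boundary edges, then $\Xi$ has at most $n^{CN}$ possible values, and $N\le Cn^2$. By \eqref{eq:weights} and \eqref{eq:mass}, $\EE N\le Cn/K$. So the Shannon entropy of $\Xi$ is at most $C(n/K)\log n=o(n)$.

Let $\QQ_\Xi$ be the conditional law of the path given $\Xi$. Each such law has a bounded density with respect to $\PP$. The mean of $\Ent(\QQ_\Xi)$ is the mutual information between $\Xi$ and the path. It is at most the Shannon entropy of $\Xi$, and hence is $o(n)$.

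Given $\Xi$, the set $\Omega$ and the densities on its boundary are deterministic. Apply Theorem \ref{thm:entropy} to $\QQ_\Xi$ and average over $\Xi$. With \eqref{eq:weights} and \eqref{eq:mass} we get
\[
\EE X\le C\eps n+CC_\eps\,\frac{K\tau}{n}\,\EE\Big[\one_{\mathcal A}\sum_b(1+u_b)\,e_b(u_b)\Big]+o(n).
\]
On light cells $1+u_b\le1+3A$. By the first bound in \eqref{eq:eb} and Corollary \ref{cor:cells}, they contribute $o(n)$. On heavy cells, the second bound in \eqref{eq:eb} gives $e_b(u_b)\le2\delta$ on $\mathcal A$. By \eqref{eq:mass}, they contribute at most $CC_\eps\delta n=C\eps n$. Thus
\begin{equation}\label{eq:upperX}
\EE X\le C\eps n+o(n).
\end{equation}

\emph{Step 4: the lower bound.} Subtracting constants from $s$ and $q$ does not change \eqref{eq:X}. By \eqref{eq:coarea}, on $\mathcal A$,
\[
\bar\EE X=\frac2{\kappa n}\sum_b\Theta_b,\qquad \Theta_b=K(s(u_b)-s_0)\nabla_t\chi(f)(b)+\tau(q(u_b)-q_0)\nabla_x\chi(f)(b).
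\]

Let $b$ be heavy. By \eqref{eq:large} and \eqref{eq:grad}, we have $\nabla_x\chi(f)(b)\le0$ and $q(u_b)-q_0\le0$. So the second term of $\Theta_b$ is non-negative, and
\[
\Theta_b\ge-C\eps K\tau u_b .
\]

Let $b$ be light. Both differences of $f$ are then at most $C_AK$ in absolute value. Since $|\chi''|\le1/(\kappa n)$, we may replace $\nabla\chi(f)$ by $\chi'(f)\nabla f$, with an error at most $C_AK^2/n$. By \eqref{eq:grad} and \eqref{eq:sign2},
\[
\Theta_b\ge K\tau\Big\{\frac c2\chi'(f(b))-C_A|I_b-J(u_b)|-C_AK/n\Big\}.
\]

It remains to see that $\chi'(f(b))$ is not small on a macroscopic set. On $\mathcal A$, the infimum of $h^n-\zeta$ over $\cO$ is approached at a point of $\cO_{\lambda/2}(z)$. Moving from that point to the right, or backward in time, does not increase $h^n$, and $\zeta$ is Lipschitz. So at least $c'n^2/(K\tau)$ cells satisfy $f(b)\le\kappa n/2$, that is, $\chi'(f(b))\ge1/2$. Here $c'>0$ does not depend on $\eps$ or $A$. By \eqref{eq:mass}, at most $C\eps n^2/(K\tau)$ of these cells are heavy.

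Summing over $b$, and using \eqref{eq:mass} and Corollary \ref{cor:cells}, we obtain
\[
\EE X\ge c''n\,\PP(\mathcal A)-C\eps n-o(n),
\]
with $c''>0$ independent of $\eps$. Together with \eqref{eq:upperX}, this gives $\limsup_n\PP(\mathcal A)\le C\eps$.
\end{proof}

\section{Identification of the limit}

Fix $(t,x)$ with $t>0$, take $T>t$, and let $0<\eps<1$.

\subsection{Upper bound}
Let $v\ge0$, and let $\varphi$ be a smooth probability density supported in $(0,\eps)$. Put
\[
\varphi_\sigma(y)=\varphi(y-x+v(t-\sigma)),\qquad \Psi(\sigma)=\int\varphi_\sigma(y)h^n(\sigma,y)\,dy .
\]
By monotonicity in space, $\Psi(t)\ge h^n(t,x+\eps)$ and $\Psi(0)\le h_0(x-vt)+o(1)$. By Dynkin's formula, up to an error that vanishes in $L^1$,
\[
\Psi(t)-\Psi(0)=\int_0^t\frac1n\sum_{j\in\Z}\varphi_\sigma(j/n)\{g(\eta_j(n\sigma))-v\eta_j(n\sigma)\}\,d\sigma .
\]
Since $\varphi$ is smooth, we may replace $g(\eta_j)$ by $W_j$, and $\eta_j$ by $\eta^K_j$. Theorem \ref{thm:repl} then replaces $W_j$ by $J(\eta^K_j)$. As $J(u)-vu\le J^*(v)$, we obtain
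\[
h^n(t,x+\eps)\le h_0(x-vt)+tJ^*(v)+o(1)
\]
in probability. Choose $v$ nearly optimal in \eqref{eq:HL}. Then, with probability tending to one,
\begin{equation}\label{eq:upper}
h^n(t,x+\eps)\le h(t,x)+\eps .
\end{equation}

\subsection{Lower bound}
If $M=0$, then $h$ is constant, and the lower bound follows from monotonicity in time. Let $M>0$. By periodicity we may assume that $x\in[0,1]$.

We first build a smooth strict subsolution. With $C_0=2M+\sup_y|h_0(y)+My|$, put
\[
h_0^\eps(y)=\frac{1-\eps}{\eps}\int_\eps^{2\eps}h_0(y+y')\,dy'-\eps My-C_0\eps .
\]
This is a Lipschitz profile of mass $M$, with slope at most $-\eps M$, and
\begin{equation}\label{eq:approx}
h_0(y+2\eps)-2C_0\eps\le h^\eps_0(y)\le h_0(y+\eps).
\end{equation}
By monotonicity, $h^n(0,y)\ge h_0^\eps(y)-o(1)$ uniformly on compact sets.

Let $h^\eps$ be the Hopf--Lax solution started from $h_0^\eps$. It is Lipschitz and satisfies $\partial_xh^\eps\le-\eps M$ and $h^\eps(\sigma,y)\le h^\eps_0(y)+\sigma$. By convexity of $J^*$, it also satisfies
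\[
\partial_th^\eps+v\,\partial_xh^\eps\le J^*(v)\qquad\text{for every }v\ge0.
\]
These differential inequalities are linear, so mollification preserves them. Let $\tilde h$ be a mollification, taken over later times, with $|\tilde h-h^\eps|\le\eps/(2T)$. Put
\[
\zeta(\sigma,y)=\tilde h(\sigma,y)-\frac{\eps}{T-\sigma},\qquad 0\le\sigma<T .
\]
Then $\partial_x\zeta<0$ and $\partial_t\zeta<J(-\partial_x\zeta)$ everywhere. Since $h^n$ is non-decreasing in time, there are $0<t_1<t_2<T$ such that, for large $n$, we have $h^n\ge\zeta$ whenever $\sigma\notin[t_1,t_2]$ and $y\in[0,1]$.

For each $z\in[t_1,t_2]\times[0,1]$, apply Theorem \ref{thm:dip} to $\zeta_z=\zeta-|\cdot-z|^2$, and let $\lambda_z$ be an admissible value of $\lambda$. Cover this compact set by finitely many of the open discs with centre $z$ and radius $\lambda_z/4$.

Let $m_n$ be the infimum of $h^n-\zeta$ over $[0,T)\times[0,1]$. Since $M_n/n\to M$, the infimum over $[0,T)\times[-1,2]$ is at least $m_n-o(1)$. Suppose that $m_n<0$. Then $m_n$ is approached in one of the discs, with centre $z$ say. So
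\[
\inf_{\cO_{\lambda_z/2}(z)}(h^n-\zeta_z)\le m_n+\frac{\lambda_z^2}{16},\qquad
\inf_{\cO_{\lambda_z}(z)\setminus\cO_{\lambda_z/2}(z)}(h^n-\zeta_z)\ge m_n+\frac{\lambda_z^2}{4}-o(1).
\]
For large $n$ this implies the event \eqref{eq:dip} with $\kappa=\lambda_z^2/8$. There are finitely many discs, so Theorem \ref{thm:dip} gives $\PP(m_n<0)\to0$. By \eqref{eq:approx}, with probability tending to one,
\begin{equation}\label{eq:lower}
h^n(t,x)\ge h(t,x+2\eps)-C\eps .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply \eqref{eq:upper} at $x-\eps$ and \eqref{eq:lower} at $x$, and let $\eps\to0$. This gives convergence at continuity points. The other statements follow because $h^n$ is monotone in each variable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LE}]
Consider a limit point $(Y,\alpha,u,k)$ in \eqref{eq:limitvec}. We showed that $k$ has conditional law $\nu_\alpha$, and that $\alpha\le1$ and $R(\alpha)\le u$. The increments of $H_j$ are dominated by those of a Poisson process, so $\EE h^n\to h$. Testing Dynkin's formula against smooth functions gives
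\[
\EE[\alpha\,|\,Y]=\partial_th(Y)=J(\rho(Y)).
\]
Fatou's lemma gives $\EE[u\,|\,Y]\le\rho(Y)$.

If $\rho(Y)\ge\rho_c$, then $\alpha$ has conditional mean $1$, and so $\alpha=1$. Otherwise
\[
\EE[R(\alpha)\,|\,Y]\le\rho(Y)=R(\EE[\alpha\,|\,Y]).
\]
The function $R$ is convex and analytic on $[0,1)$. It is not linear, because $Z$ has a finite radius of convergence. Hence it is strictly convex, and Jensen's inequality forces $\alpha=J(\rho(Y))$. Finally, the site $i$ in \eqref{eq:limitvec} is uniform and lies within $o(n)$ of $j$.
\end{proof}

\section{Proof of Lemma \ref{lem:heavy}}\label{sec:heavy}

The idea is that a large pile feeds the sites to its right at nearly unit rate. We may assume that $\delta<1/4$, and we prove the lemma with $4\delta$ in place of $\delta$.

Construct the process from independent unit-intensity Poisson processes on $[0,\infty)\times[0,\bar g]$, one for each site. A point $(t,y)$ at the site $j$ triggers a jump if $y\le g(\eta_j(t-))$. There are $O(n^2)$ cells, so we may discard any event of probability at most $Ce^{-cK}$ for a given cell and site. In particular, we may assume that $I_b\le2\bar g$ for all cells.

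Choose $k_0$ such that $g(k)\ge1-\delta$ for $k>k_0$. Let $N_j$ count the points at $j$ with $y\le1-\delta$. Fix a cell $b$ and a site $j$ with $j_b<j<j_b+3K$.

For any site $i$ and any $t\ge t_b$, let $t'$ be the supremum of the times in $[t_b,t]$ at which $\eta_i\le k_0$. Then $\eta_i(t')\le k_0+1$, and every point of $N_i$ in $(t',t]$ triggers a jump. Hence
\[
H_i(t)\ge H_{i-1}(t')-(k_0+1)+N_i(t',t].
\]
If there is no such time, then $H_i(t)\ge H_i(t_b)+N_i(t_b,t]$.

Iterate these inequalities, starting from $i=j$ and $t=t_b+2\tau$. Stop on reaching either the time $t_b$ or the site $j_b-K$. This takes at most $4K$ steps. If $b$ is heavy, then $H_{j_b-K}(t_b)\ge H_j(t_b)+3\tau$. Since $H$ is monotone in both variables, we conclude that for heavy $b$,
\begin{equation}\label{eq:queue}
H_j(t_b+2\tau)-H_j(t_b)\ge\min\{3\tau,\Pi\}-4K(k_0+1).
\end{equation}
Here $\Pi$ is the minimum of $\sum_{i=0}^{m-1}N_{j-i}(\sigma_{i+1},\sigma_i]$ over $m\le4K$ and over times $t_b=\sigma_m\le\dots\le\sigma_0=t_b+2\tau$.

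To bound $\Pi$, shrink each interval so that its endpoints lie in $t_b+\Z$. The resulting families of intervals are determined by the integer parts of the numbers $\sigma_i-t_b$. So there are at most
\[
4K\binom{2\tau+4K}{4K}\le e^{CK\log A}
\]
of them. For each family, the sum is a Poisson variable with mean at least $(1-\delta)(2\tau-4K)$. If $A$ is large, it is below $2\tau(1-2\delta)$ with probability at most $e^{-c\delta^2AK}$. Hence, for large $A$, we have $\Pi\ge2\tau(1-2\delta)$ outside an event of probability $e^{-K}$. For large $A$, the right side of \eqref{eq:queue} is then at least $2\tau(1-3\delta)$.

Finally, the left side of \eqref{eq:queue} differs from $\int_{t_b}^{t_b+2\tau}g(\eta_j)\,dt$ by a martingale with unit jumps and jump intensity at most $\bar g$. This martingale exceeds $2\delta\tau$ with probability at most $e^{-c\delta^2\tau}$. Therefore, with probability tending to one,
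\[
\frac1{2\tau}\int_{t_b}^{t_b+2\tau}g(\eta_j(t))\,dt\ge1-4\delta
\]
for all heavy cells $b$ and all $j_b<j<j_b+3K$. The quantity $\langle W\rangle_b$ is an average of these integrals, which completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ABBS} G. Amir, C. Bahadoran, O. Busani and E. Saada, Hydrodynamics and relaxation limit for multilane exclusion process and related hyperbolic systems, arXiv:2501.19355.

\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, Euler hydrodynamics of one-dimensional attractive particle systems, \emph{Ann. Probab.} 34 (2006), 1339--1369.

\bibitem{BG} L. Bertini and G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997), 571--607.

\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, Minimal entropy conditions for Burgers equation, \emph{Quart. Appl. Math.} 62 (2004), 687--700.

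\bibitem{Evans} M. R. Evans, Phase transitions in one-dimensional nonequilibrium systems, \emph{Braz. J. Phys.} 30 (2000), 42--57.

\bibitem{Fritz} J. Fritz, Entropy pairs and compensated compactness for weakly asymmetric systems, \emph{Adv. Stud. Pure Math.} 39 (2004), 143--171.

\bibitem{FN} J. Fritz and K. Nagy, On uniqueness of the Euler limit of one-component lattice gas models, \emph{ALEA} 1 (2006), 367--392.

\bibitem{FT} J. Fritz and B. T\'oth, Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas, \emph{Comm. Math. Phys.} 249 (2004), 1--27.

\bibitem{GJS} P. Gon\c{c}alves, M. Jara and S. Sethuraman, A stochastic Burgers equation from a class of microscopic interactions, \emph{Ann. Probab.} 43 (2015), 286--338.

\bibitem{GSS} S. Grosskinsky, G. M. Sch\"utz and H. Spohn, Condensation in the zero range process: stationary and dynamical properties, \emph{J. Stat. Phys.} 113 (2003), 389--410.

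\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988), 31--59.

\bibitem{Hayashi} K. Hayashi, Equilibrium fluctuations for totally asymmetric interacting particle systems, arXiv preprint, January 2022.

\bibitem{Jensen} L. Jensen, \emph{Large deviations of the asymmetric simple exclusion process in one dimension}, Ph.D. thesis, New York University, 2000.

\bibitem{Kaluza} T. Kaluza, \"Uber die Koeffizienten reziproker Potenzreihen, \emph{Math. Z.} 28 (1928), 161--170.

\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang, Dynamic scaling of growing interfaces, \emph{Phys. Rev. Lett.} 56 (1986), 889--892.

\bibitem{KR} K. H. Karlsen and N. H. Risebro, A note on front tracking and the equivalence between viscosity solutions of Hamilton--Jacobi equations and entropy solutions of scalar conservation laws, \emph{Nonlinear Anal.} 50 (2002), 455--469.

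\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling limits of interacting particle systems}, Springer, 1999.

\bibitem{Kos} E. Kosygina, The behavior of the specific entropy in the hydrodynamic scaling limit, \emph{Ann. Probab.} 29 (2001), 1086--1110.

\bibitem{Leo} C. L\'eonard, Girsanov theory under a finite entropy condition, \emph{S\'eminaire de Probabilit\'es XLIV}, Springer, 2012, 429--465.

\bibitem{LS} M. Loulakis and M. G. Stamatakis, Generalized Young measures and the hydrodynamic limit of condensing zero-range processes, arXiv preprint, 2019.

\bibitem{Panov} E. Yu. Panov, Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy, \emph{Math. Notes} 55 (1994), 517--525.

\bibitem{Rez} F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\Z^d$, \emph{Comm. Math. Phys.} 140 (1991), 417--448.

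\bibitem{SH} G. M. Sch\"utz and R. J. Harris, Hydrodynamics of the zero-range process in the condensation regime, \emph{J. Stat. Phys.} 127 (2007), 419--430.

\bibitem{Sep} T. Sepp\"al\"ainen, Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process, \emph{Ann. Probab.} 27 (1999), 361--415.

\bibitem{Sta} M. G. Stamatakis, Hydrodynamic limit of mean zero condensing zero range processes with sub-critical initial profiles, \emph{J. Stat. Phys.} 158 (2015), 87--104.

\bibitem{Tartar} L. Tartar, Compensated compactness and applications to partial differential equations, in \emph{Nonlinear analysis and mechanics: Heriot-Watt Symposium IV}, Pitman, 1979, 136--212.

\bibitem{Var} S. R. S. Varadhan, Large deviations for the asymmetric simple exclusion process, \emph{Adv. Stud. Pure Math.} 39 (2004), 1--27.

\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991), 63--80.

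\end{thebibliography}

\end{document}
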